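\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Exact phase domain walls in deep water surface gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that phase domain walls exist as exact steady solutions of the three-dimensional Euler equations for gravity waves on deep water, without surface tension or forcing. The wall lies along the centre line of a wide tank and joins two Stokes waves in antiphase. Such walls were previously known from envelope equations, formal expansions and experiments. For every sufficiently small steepness $\e$ we obtain them in tanks whose width exceeds that of the wall by any fixed power of $1/\e$. The fraction of widths left out is smaller than any prescribed power of $\e$. The black soliton of the nonlinear Schr\"odinger equation is the leading term of the solution, and the multiple scales series describes it to any prescribed order. The obstacle is an infinite family of resonances with oblique harmonics. It is overcome by showing that the small eigenvalues of the linearised problem move monotonically with the width of the tank.
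\end{abstract}

\maketitle

A domain wall is the layer across which one uniform state of a medium gives way to another. When the two states are wave trains of opposite phase, the wall is a line along which crests face troughs. Dispersion tends to spread such a line, and it can keep its shape only if nonlinearity restores the balance.

For deep water waves this balance was found by Roberts and Peregrine \cite{RP}, whose formal expansion for long-crested waves contains a phase jump with a hyperbolic tangent profile. Related patterns were produced in the laboratory and described by coupled envelope equations \cite{HHS,HPS}. Tsitoura, Gietz, Chabchoub and Hoffmann \cite{TGCH} then obtained aligned and oblique walls as dark solitons of the 2D+1 nonlinear Schr\"odinger equation (NLS), and observed them in a tank.

These results do not decide whether the water wave equations themselves have a wall of permanent form. The NLS has been justified for localised packets over a finite time \cite{Totz}. The classical existence proofs for steady three-dimensional waves use surface tension \cite{RS,CN,GM}. For pure gravity waves on deep water there are small divisors, and the closest result is that of Iooss and Plotnikov \cite{IP1}. They fix the aspect ratio of a doubly periodic pattern, in a set of full measure, and construct waves for most amplitudes below a threshold depending on that ratio. The transverse envelope is then a cosine to leading order. The asymmetric and quasi-periodic waves of \cite{IP2,FMT} are likewise small perturbations of a fixed finite sum of linear waves. A wall belongs to the opposite regime, in which the product of steepness and transverse period is large.

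The present study establishes existence in this regime for the stationary wall of \cite{TGCH}, the one with phase difference $\pi$. We take from \cite{IP1} the idea of straightening the surface streamlines. The splitting into regular and singular modes is due to Craig and Wayne \cite{CW}, and we use it in a Sobolev form like that of Berti and Bolle \cite{BB}. Parameter exclusion by eigenvalue variation is also a known device \cite{Bo,BB}. The main new step is a monotonicity property in the tank width, which follows from the stiffness of the black soliton and holds uniformly for wide tanks.

We choose units in which gravity and the carrier wavenumber equal one, and a frame moving along $x$ with speed $c$. With surface elevation $\eta(x,y)$, velocity potential $c\Phi(x,y,z)$ and $\mu=c^{-2}$, the steady equations are
\begin{align}
\Delta\Phi&=0 &&(z<\eta),\nonumber\\
\Phi_z-\eta_x\Phi_x-\eta_y\Phi_y+\eta_x&=0 &&(z=\eta),\label{euler}\\
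\mu\eta-\Phi_x+\tfrac12(\Phi_x^2+\Phi_y^2+\Phi_z^2)&=0 &&(z=\eta).\nonumber
\end{align}
The velocity vanishes as $z\to-\infty$, and $\Phi_y=0$ on the sides $y=\pm W$ of the tank. We define $\e>0$ by $c^2=1+\e^2$. The Stokes wave of this speed, $\eta_S(x)=\e\cos x+\frac12\e^2\cos2x+\dots$, is analytic in $\e$ \cite{LC}.

\medskip\noindent\textbf{Theorem.} \textit{For every integer $m\ge3$ there are $C,\e_0>0$ with the following property. Let $0<\e<\e_0$ and $\e^{-1-1/m}\le W_0\le\e^{-m}$. There is a closed set $\mathcal W\subset[W_0,2W_0]$ of measure at least $(1-\e^m)W_0$ such that, for each $W\in\mathcal W$, Eqs.~\eqref{euler} have a solution of class $C^m$ in the tank. It is $2\pi$-periodic in $x$, satisfies $\eta(-x,y)=\eta(x,y)=\eta(x+\pi,-y)$, and obeys
\begin{align}
\big|\eta-\e\tanh(\e y)\cos x-\tfrac12\e^2\tanh^2(\e y)\cos2x\big|&\le C\e^3 &&(|y|\le W),\label{main1}\\
|\eta(x,y)-\eta_S(x)|+|\eta(x,-y)-\eta_S(x+\pi)|&\le C(\e e^{-\e y}+\e^m) &&(0\le y\le W).\label{main2}
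\end{align}
Moreover, $\eta$ agrees with the series \eqref{series}, summed to order $m$, up to $C\e^m$ in $C^m$.}\medskip

In physical units the leading term is $a_0\tanh(a_0\kappa^2y)\cos\kappa(x-ct)$, with amplitude $a_0$ and wavenumber $\kappa$. This is the black soliton wall. The difficulty is already visible for the flat surface. At $c=1$ a mode $e^{i(nx+ly)}$ is steady when $\sqrt{n^2+l^2}=n^2$, so every harmonic $n\ge2$ of the wall resonates with oblique waves having $l=\pm n\sqrt{n^2-1}$. No finite order of an envelope expansion detects these waves.

We first construct the wall to high order. Put $Y=\e y$ and
\begin{equation}
\eta\sim\sum_{j\ge1}\e^j\eta_j(x,Y),\qquad \Phi\sim\sum_{j\ge1}\e^j\Phi_j(x,Y,z).\label{series}
\end{equation}
Here $\eta_j$ is a finite cosine series and $\Phi_j$ a finite sine series in $x$, with harmonics $n\equiv j\pmod2$. The coefficient of harmonic $n$ has parity $(-1)^n$ in $Y$. Laplace's equation makes the $n$-th coefficient of $\Phi_j$ a polynomial in $z$ times $e^{nz}$, determined by its value at $z=0$ and by lower orders. Expanding the surface conditions about $z=0$ gives
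\[
\eta_1=A\cos x,\qquad \Phi_1=Ae^z\sin x,\qquad \eta_2=\tfrac12A^2\cos2x,\qquad\Phi_2=0 .
\]
At third order write the first harmonics as $A_3\cos x$ and $(B_3-\frac12A''z)e^z\sin x$. The two surface conditions read
\[
B_3-A_3-\tfrac12A''+\tfrac58A^3=0,\qquad A_3-B_3-A+\tfrac38A^3=0 .
\]
Their sum is the stationary NLS $-\frac12A''-A+A^3=0$, and we take $A=\tanh Y$.

At every later order the harmonics $n\ge2$ are found from a $2\times2$ system with determinant $n-n^2\ne0$, and the mean level from Bernoulli's condition. The first harmonic $A_j$ of $\eta_j$ is fixed at order $j+2$ by the linearised NLS,
\[
-\tfrac12A_j''+(3A^2-1)A_j=\text{a known odd function}.
\]
The only bounded homogeneous solution, $\operatorname{sech}^2Y$, is even. The Green function for odd data is $O(e^{-2|Y-Y'|})$ on the half line. By induction, all coefficients exist, are holomorphic for $|\operatorname{Im}Y|<1$, and approach limits at the rate $e^{-|\operatorname{Re}Y|}$ on narrower strips. The limits at $+\infty$ solve the $y$-independent recursion with $A=1$. That recursion has a unique solution, so they are the coefficients of $\eta_S$.

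We sum \eqref{series} to a large order $J$ and put $\theta=y/W$. With a smooth even cutoff in $\theta$, we blend the sums into their limits at $Y=\pm\infty$ over $\frac13\le|\theta|\le\frac23$. Since $\e W\ge\e^{-1/m}$, this changes them by less than any power of $\e$. Even reflection at the sides produces functions $\bar\eta,\bar\Phi$ of period $4W$ in $y$. We call a function symmetric if it is invariant under $(x,y)\mapsto(x+\pi,-y)$ and $y\mapsto2W-y$. Elevations are always even in $x$ and potentials odd, so the side conditions hold automatically for symmetric solutions.

Let $\|\cdot\|_s$ be the Sobolev norm on the fixed torus of $(x,\theta)$. We write $f\lesssim g$ for $f\le\e^{-C}g$, where $C$ may depend on $m$ and the Sobolev indices, but not on $J$ or on the truncation $N$ introduced below. In contrast, $O(\cdot)$ and ordinary constants $C,c_0>0$ are uniform in $\e$, $W$ and $N$. The letter $p$ denotes a sufficiently large absolute integer. We fix $s_1=m+p+105$, then an exponent $J_1=J_1(m)$ large enough for the estimates below. The order $J\ge J_1$ is chosen at the end, and $\e_0$ after it.

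For $\eta=\bar\eta+u$, solve the first two equations of \eqref{euler} for $\Phi$, and call the left side of the third $F(u,W)$. The shift $z\mapsto z-\eta$ turns the equations for $\Phi$ into a Neumann problem in a half space, with coefficient matrix $I+O(\e)$ in the variables $(x,y,z)$. Functions odd in $x$ satisfy Poincar\'e's inequality with constant one. The Lax--Milgram lemma therefore applies, also for complex $u$ and $W$ with $\|u\|_{s_1}\le\e^{J_1-1}$ and $\operatorname{dist}(W,[W_0,2W_0])\le1$. Horizontal differentiation and interpolation, as in \cite{La}, show that $F$ is holomorphic there and that
\begin{equation}
\|F(u,W)\|_s\lesssim1+\|u\|_{s+p},\qquad \|F(0,W)\|_s\lesssim\e^J .\label{tame}
\end{equation}
The second bound holds because $\bar\eta,\bar\Phi$ satisfy \eqref{euler} up to $O(\e^{J+1})$. The same elliptic estimate shows that the exact potential for $u=0$ differs from $\bar\Phi$ by $\lesssim\e^J$. By Cauchy's estimates, on a slightly smaller domain the first and second derivatives of $F$ in $(u,W)$ are $\lesssim1$ from $H^{4+p}$ to $H^4$.

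We call a real symmetric family $u(W)$, $W\in[W_0,2W_0]$, admissible if it is Lipschitz and $\|u\|_{s_1}+\|\partial_Wu\|_{s_1}\le\e^{J_1}$. We now linearise at such a $u$. Let $G$ be the Dirichlet--Neumann operator of the surface, and set
\[
V=(\Phi_x-1,\Phi_y)|_{z=\eta},\qquad a=\mu+V\cdot\nabla(\Phi_z|_{z=\eta}) .
\]
Let $\zeta$ be a variation of $\eta$, and $\varphi$ the surface value of the resulting variation of $\Phi$. The two surface conditions give \cite{La,IP1}
\[
G\varphi=\nabla\cdot(V\zeta),\qquad F'\zeta=a\zeta+V\cdot\nabla\varphi .
\]
Hence $F'\zeta=f$ is solved by
\begin{equation}
\zeta=\frac{f-V\cdot\nabla\varphi}{a},\qquad \mathcal L\varphi:=G\varphi+\nabla\cdot\Big(\frac Va\,V\cdot\nabla\varphi\Big)=\nabla\cdot\frac{Vf}{a}.\label{lin}
\end{equation}
An error $e$ added to the right side of the last equation gives $F'\zeta-f=-V\cdot\nabla G^{-1}e$.

We next pass to coordinates that follow the streamlines. Let $y(x,y_0)$ solve $y_x=V_2/V_1$ with $y(\pi/2,y_0)=y_0$. Since $V_2/V_1$ is odd and periodic in $x$, this solution is even and $2\pi$-periodic. Let $X=(x,y,\eta)$ be the corresponding surface point, and put $b=V_1^2y_{y_0}/a$ and $q_0=|X_x|$, with $X_x$ taken at fixed $y_0$. Let $\nu(y_0)$ be the mean in $x$ of $(q_0/b)^{1/2}$, and define
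\[
\xi=\frac1\nu\int_0^x(q_0/b)^{1/2}dx',\qquad \tau=\int_0^{y_0}\nu^{-2}dy_0',\qquad W'=\tau(W).
\]
These coordinates preserve the parities and symmetries, with $W'$ in place of $W$. With $q=|X_\xi|=q_0/\xi_x$ we have $b\,\xi_x\nu^2=q$, and so
\[
\int a^{-1}(V\cdot\nabla\varphi)^2\,dx\,dy=\int q\,\varphi_\xi^2\,d\xi\,d\tau .
\]
Let $\mathbf n$ be the upward unit normal and $h_0=|X_\xi\times X_\tau|/q$. We map the half space $z<0$ onto the fluid by
\[
\Theta(\xi,\tau,z)=X+z\mathbf e_3+ze^z(h_0\mathbf n-\mathbf e_3).
\]
This is a diffeomorphism because $D\Theta=I+O(\e)$. The Dirichlet integral acquires the coefficient matrix $qQ=\det(D\Theta)\,(D\Theta^TD\Theta)^{-1}$. The choice of $h_0$ gives
\begin{equation}
Q_{\tau\tau}=Q_{zz}=1,\qquad Q_{\xi z}=Q_{\tau z}=0\qquad\text{at }z=0 .\label{bdry}
\end{equation}

Write $\Gamma=(Q-I,q-1)$. The same construction can be applied to the explicit sums \eqref{series} on the whole line. It gives coefficients $\Gamma_\infty(\xi,\e\tau,z;\e)$ that do not involve $W$, are smooth in all arguments, vanish at $\e=0$, and approach limits exponentially in $\e\tau$. All steps of the construction depend smoothly on the data, with bounds $\lesssim1$ and a fixed loss of derivatives. Thus on $|\tau|\le W'$ the difference $\Gamma-\Gamma_\infty$ and its $W$-derivative are $\lesssim\e^{J_1}$ in $C^4$. It follows that, in $C^3$,
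\begin{equation}
\Gamma=\e\Gamma_1+\e^2\Gamma_2+O(\e^3),\qquad \partial_\tau\Gamma=O(\e^2),\qquad W\partial_W\Gamma=O(\e).\label{coef}
\end{equation}
Here $\Gamma_1,\Gamma_2$ are trigonometric polynomials in $\xi$ with coefficients depending on $(\e\tau,z)$, and $\Gamma_1$ contains only first harmonics. The derivative in $W$ is taken at fixed $\tau/W'$. Its bound comes from $\tau\partial_\tau\Gamma_\infty=O(\e)$, that is, from the localisation of the wall. Similarly $W'/W$ and $dW'/dW$ are $1+O(\e)$. The usual tame estimates for products, flows, compositions and inverses \cite{Ha} give $\|\Gamma\|_{C^{d+3}}\lesssim1+\|u\|_{d+p}$, and the same type of bound for the coordinate change.

Substituting $\varphi=q^{-1/2}v$ turns $\mathcal L$ into a self-adjoint operator $L$ on functions odd in $\xi$. With $\langle\cdot\rangle$ the mean over $(\xi,\tau)$ and $\gamma=\frac12\nabla\ln q$, it is given by
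\begin{equation}
\langle wLv\rangle=\int_{-\infty}^0\big\langle Q(\nabla\phi-\gamma\phi)\cdot(\nabla\chi-\gamma\chi)\big\rangle\,dz-\big\langle v_\xi w_\xi+q^{-1/2}(q^{1/2})_{\xi\xi}\,vw\big\rangle .\label{form}
\end{equation}
In this formula $\chi$ is the extension of $w$ that solves the elliptic equation of the first term, and $\phi$ is any extension of $v$. Fourier modes are labelled by $K=(n,l)$, with $n\ne0$ and $l=\pi k/(2W')$, $k\in\mathbb Z$. We write
\[
L=D+R,\qquad D=|K|-n^2,\qquad\Lambda=|n| .
\]
Let $\|\cdot\|$ be the root mean square norm and $\|v\|_\pm=\||K|^{\pm1/2}v\|$, the norms of $H^{\pm1/2}$. The proof rests on three properties of $L$. The first says that $R$ costs one derivative along the streamlines and none across them.

\medskip\noindent\textbf{(A)} \textit{On a fixed small ball in $C^3$ of complex coefficients with the given parities in $\xi$ and satisfying \eqref{bdry}, $R$ is holomorphic in $\Gamma$ and
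\begin{equation}
\|Rv\|_-\le C\|\Gamma\|_{C^3}\|\Lambda v\|_- .\label{A}
\end{equation}
For admissible $u$, as maps from $H^{1/2}$ to $H^{-1/2}$, we have $R=O(\e)$, $W\partial_WR=O(\e)$ and $[\partial_\tau,R]=O(\e^2)$.}\medskip

To see this, note that Lax--Milgram gives holomorphy and $\|\chi\|_{H^1}\le C\|w\|_+$. Choose $\phi=e^{z|K|}v$ in \eqref{form}. The terms without $\Gamma$ sum to $\langle wDv\rangle$. The functions $\phi$, $\phi_\xi$ and $z\nabla\phi$ are all bounded in $L^2$ of the half space by $C\|\Lambda v\|_-$. By \eqref{bdry}, this controls every remaining volume term except those with integrands $Q_{\xi\tau}\phi_\tau\chi_\xi$ and $(Q\gamma)_\tau\phi_\tau\chi$, where the subscripts on $Q$ and $Q\gamma$ denote components. The second is integrated by parts in $\tau$. For the first we use
\[
\langle Q_{\xi\tau}\phi_\tau\chi_\xi\rangle=\langle\partial_\xi(Q_{\xi\tau}\phi)\chi_\tau-(\partial_\tau Q_{\xi\tau})\phi\chi_\xi\rangle .
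\]
The remaining surface term is multiplication by a small $C^1$ function. This proves \eqref{A}.

The commutator with $\partial_\tau$ is the derivative of $R$ in the direction $\partial_\tau\Gamma$. A change of $W'$ at fixed $\tau/W'$ only rescales $\partial_\tau$ in \eqref{form}. As a form on $H^{1/2}$, $R$ is therefore holomorphic in $\Gamma$ and in this scale factor near $1$, and is bounded by $C\|\Gamma\|_{C^3}$. Cauchy's estimates and \eqref{coef} give the other assertions of (A).

Let $P_N$ project onto $|n|,|k|\le N$, where $N\ge\e^{-m-1}$, and let $L_N=P_NLP_N$ act on symmetric functions. We call $W$ good for $N$ if $L_N$ is invertible with $\|L_N^{-1}\|\le N^3$. The second property is that most widths are good.

\medskip\noindent\textbf{(B)} \textit{For an admissible family $u$, the widths that are not good for $N$ have measure at most $CW_0/N$.}\medskip

Suppose $L_Nv=\lambda v$ with $\|v\|=1$ and $|\lambda|\le\e^3$. Fix a small constant $l_0\in(0,1)$ and divide the modes into three groups:
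\[
1:\ |n|=1,\ |l|\le l_0;\qquad e:\ |n|\ge2,\ |l|\le l_0|n|;\qquad h:\ |l|>l_0|n| .
\]
Subscripts denote the corresponding components and blocks. On group $e$ we have $D\le-c_0|K|$. So $L_{ee}$ has a uniformly bounded inverse from $H^{-1/2}$ to $H^{1/2}$, and $\|v_e\|_+\le C\e\|v\|_+$. Eliminating $v_e$ gives
\begin{equation}
Hv_1=-R_{1h}v_h+O(\e^2\|v_h\|_++\e^3\|v\|_+),\qquad H=L_{11}-R_{1e}L_{ee}^{-1}R_{e1}.\label{fesh}
\end{equation}
The operator $H$ is defined on all functions in group 1, symmetric or not. With $\Pi_1$ the projection on that group, we claim that
\begin{equation}
Hw=Dw+\e^2\Pi_1U(\e\tau)w+O(\e^2\|w_\tau\|+\e^3\|w\|),\qquad U=3A^2-1 ,\label{H}
\end{equation}
where $U(\e\tau)$ is continued evenly beyond $|\tau|=W'$.

Indeed, expand $R$ by (A) and \eqref{coef}. The first order term shifts $n$ by $\pm1$ and does not contribute to $L_{11}$. The second order terms of $H$ are finite sums of products of two kinds of factors. The first kind are multiplications by slowly varying coefficients. The second are Fourier multipliers: the flat harmonic extension, the solution operator of the flat Dirichlet problem, and $D^{-1}$ on group $e$. Only finitely many $n\neq0$ occur, and for these each symbol differs from its value at $l=0$ by at most $C|l|$. Replace the symbols successively by their values at $l=0$. A $\tau$-derivative of a coefficient costs a factor $\e$, so the error is the one stated in \eqref{H}. What remains is multiplication by a smooth real function $U(\e\tau)$, determined by $\Gamma_1$ and $\Gamma_2$ and independent of $\e,W,N,u$.

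Translation invariance identifies $U$. Take $u=0$ and no truncation. Differentiating the second bound of \eqref{tame} in $y$ shows that $\zeta=\bar\eta_y$ is annihilated by $F'$ up to $\lesssim\e^J$. The associated $\varphi$ is $\Phi_y|_{z=\eta}$. Hence $\|Lv^0\|\lesssim\e^J$ for
\[
v^0=\e^{-2}q^{1/2}\Phi_y|_{z=\eta}=\operatorname{sech}^2(\e\tau)\sin\xi+\e r\qquad(|\tau|\le W').
\]
Up to errors $\lesssim\e^J$, the remainder $r$ is slowly varying and exponentially localised. In particular $\|v^0_h\|_+\le C\e^2\|v^0\|$. The elimination leading to \eqref{fesh} then gives $\|Hv_1^0\|\le C\e^3\|v^0\|$. On group 1 we have $D=l^2/2+O(l^4)$. Dividing by $\e^2\|v^0\|$ and letting $\e\to0$ yields $(-\frac12\partial_Y^2+U)\operatorname{sech}^2Y=0$. Thus $U=3A^2-1$, which proves \eqref{H}.

The wall is stiff against symmetric perturbations, whose envelope $f$ is odd. For $f(0)=0$ and $T\ge1$, integration by parts gives
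\[
E[f]:=\int_0^T\big[\tfrac12f'^2+Uf^2\big]dY=\int_0^T\big[\tfrac12A^2\big((f/A)'\big)^2+2A^2f^2\big]dY+\frac{A'(T)}{2A(T)}f(T)^2 .
\]
So $E[f]\ge2\int A^2f^2$, and also $E[f]\ge\frac12\int f'^2-\int f^2$. Together with $\int_0^{1/2}f^2\le\frac14\int f'^2$, these imply $E[f]\ge c_0\int(f'^2+f^2)$, uniformly in $T$. On group 1, $D\ge(\frac12-\frac18l_0^2)l^2$. For small $l_0$ and $\e$, Eq.~\eqref{H} therefore yields
\begin{equation}
\langle v_1Hv_1\rangle\ge c_0\big(\e\|v_1\|+\|\partial_\tau v_1\|\big)^2.\label{stiff}
\end{equation}
Since $|l|>l_0$ on group $h$, we can write $v_h=\partial_\tau w$ with $\|w\|_+\le C\|v_h\|_+$. Integration by parts and (A) give
\[
|\langle v_1Rv_h\rangle|\le C\e\|v_h\|_+\big(\|\partial_\tau v_1\|+\e\|v_1\|\big).
\]
Inserting this and \eqref{stiff} into \eqref{fesh}, we find $\|v_1\|\le C(\|v_h\|_++\e\|v\|_+)$. Hence $\|v\|_+\le C\|v_h\|_+$: an eigenvector with a small eigenvalue has a fixed share of its energy in oblique modes.

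The ordered eigenvalues of $L_N$ are Lipschitz in $W$. Almost everywhere their derivatives equal $\langle v\,\partial_WL_N\,v\rangle$ for some corresponding unit eigenvector. As $W'\partial_{W'}D=-l^2/|K|$, and $l^2/|K|\ge c_0|K|$ on group $h$, we obtain
\begin{equation}
W\frac{d\lambda}{dW}=-(1+O(\e))\sum_K\frac{l^2}{|K|}|v_K|^2+O(\e)\|v\|_+^2\le-c_0\qquad\text{whenever }|\lambda|\le\e^3 .\label{mono}
\end{equation}
Each eigenvalue thus crosses $[-N^{-3},N^{-3}]$ at most once, on an interval of length at most $CW_0N^{-3}$. There are at most $CN^2$ eigenvalues, and (B) follows.

The third property converts the bound on $L_N^{-1}$ into an estimate for high derivatives.

\medskip\noindent\textbf{(C)} \textit{Let $u$ be smooth and admissible, let $W$ be good for $N$, and let $S\ge100$ be an integer. There is a real linear operator $\mathcal R$ on symmetric elevations such that
\begin{align}
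\|\mathcal Rf\|_0&\lesssim N^p\|f\|_4,\nonumber\\
\|\mathcal Rf\|_S+N^S\|F'\mathcal Rf-f\|_4&\lesssim N^{p+S/10}\big(\|f\|_{S+p}+(1+\|u\|_{S+p})\|f\|_4\big).\label{C}
\end{align}}

We first study $L_Nv=g$. With $w=\Lambda v$ it reads $(\tilde D+\tilde R)w=g$, where $\tilde D=D\Lambda^{-1}$ and $\tilde R=P_NR\Lambda^{-1}P_N$. We work in $H^{-1/2}$. There $\|\tilde R\|\le\frac18$ by (A), and the inverse of $\tilde D+\tilde R$ on symmetric functions has norm at most $N^5$. Put $|w|_s=\|(1+l^2)^{s/2}w\|_-$. For an operator $Z$, let $[Z]_d$ be the largest norm of $Z$ and its first $d$ iterated commutators with $\partial_\tau$.

Call a mode singular (s) if $|\tilde D|\le\frac14$, and regular (r) otherwise. The inverse $T$ of the regular block exists by a Neumann series. Elimination gives
\[
w_{\rm r}=T(g_{\rm r}-\tilde R_{\rm rs}w_{\rm s}),\qquad(\tilde D+Z)w_{\rm s}=g_{\rm s}-\tilde R_{\rm sr}Tg_{\rm r},\qquad Z=\tilde R_{\rm ss}-\tilde R_{\rm sr}T\tilde R_{\rm rs}.
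\]
On symmetric functions $(\tilde D+Z)^{-1}$ is a block of the full inverse, so its norm is at most $N^5$.

The operators $\tilde R,T,Z$ are bounded holomorphic functions of $\Gamma$ on a fixed ball. Conjugating them by a translation in $\tau$ translates $\Gamma$. The chain rule and interpolation therefore give
\[
[\tilde R]_d+[T]_d+[Z]_d\lesssim1+\|u\|_{d+p}.
\]
By Leibniz's rule and interpolation, each of them maps a function $w$ to one whose norm $|\cdot|_s$ is $\lesssim|w|_s+(1+\|u\|_{s+p})|w|_0$.

The singular modes with $|n|=j$ form a cluster of at most $CWj$ modes, on which
\[
j^2-\tfrac j4-\tfrac87\le|l|\le j^2+\tfrac j4 .
\]
Two different clusters are thus separated in $l$ by at least $|j^2-j'^2|/3$. A matrix element of the $d$-fold commutator is $(i(l-l'))^d$ times that of $Z$. So the blocks of $Z$ between different clusters satisfy
\[
\|Z_{jj'}\|\lesssim(jj')^{1/2}|j^2-j'^2|^{-d}[Z]_d .
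\]
Let $\omega$ be multiplication by $j^{2s}$ on cluster $j$, with $s\ge50$. It preserves symmetry, commutes with $\tilde D$, and makes $\|\omega w_{\rm s}\|_-$ equivalent to $|w_{\rm s}|_s$. The diagonal blocks drop out of $[Z,\omega]$. We sum the others using $d=103$ when $j\le2j'$, and $d=s+2$ when $j>2j'$. Since $[Z]_{103}\lesssim1$ by the choice of $s_1$, the result is
\[
\|[Z,\omega]w_{\rm s}\|_-\lesssim|w_{\rm s}|_{s-50}+(1+\|u\|_{s+p})|w_{\rm s}|_0 .
\]
Now apply $(\tilde D+Z)^{-1}$ to the equation for $\omega w_{\rm s}$. The term $N^5|w_{\rm s}|_{s-50}$ is absorbed by interpolation, at a cost $\lesssim N^{s/10}|w_{\rm s}|_0$. With $|w|_0\le N^5|g|_0$ and the formula for $w_{\rm r}$, we obtain
\begin{equation}
|w|_s\lesssim N^{10+s/10}\big(|g|_s+(1+\|u\|_{s+p})|g|_0\big).\label{high}
\end{equation}

This controls the $\tau$-derivatives of $v$. The remaining ones follow from the equation $n^2v=|K|v+P_NRv-g$. Differentiating the elliptic problem in \eqref{form} horizontally gives
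\[
\|Rv\|_{s-2}\lesssim\|v\|_{s-1/2}+(1+\|u\|_{s+p})\|v\|_1 ,
\]
where Sobolev norms now refer to $(\xi,\tau/W')$. We also have $\|v\|_s\lesssim\|\partial_\tau^sv\|+\|n^2v\|_{s-2}$. After absorbing $\|v\|_{s-1/2}$ by interpolation, \eqref{high} yields
\[
\|v\|_s\lesssim N^{p+s/10}\big(\|g\|_{s+p}+(1+\|u\|_{s+p})\|g\|_0\big).
\]

To define $\mathcal Rf$, transform the right side of the equation for $\varphi$ in \eqref{lin} to the new variables, and call it $g$. Set $v=L_N^{-1}P_Ng$, transform back, and form $\zeta$ by \eqref{lin}. The only error is $(1-P_N)(Lv-g)$, whose $H^5$ norm is at most $CN^{7-S}\|Lv-g\|_{S-2}$. The tame bounds for the coordinate change and the error formula after \eqref{lin} now give \eqref{C}.

With (B) and (C) we can correct $\bar\eta$ to an exact solution by a Nash--Moser iteration. Put
\[
\beta=s_1+4p,\qquad\alpha=2\beta+4,\qquad S=40\alpha,\qquad N_{i+1}=N_i^{5/4},\qquad\rho_i=N_i^{-\alpha}.
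\]
Let $N_0\ge\e^{-J_1-m-1}$ be a power of $1/\e$ so large that every implicit factor in the estimates below is at most $N_0^{1/2}$. Then choose $J$ so that \eqref{tame} gives $\|F(0,W)\|_4\le N_0^{-2\alpha}$.

We construct admissible families $u_i$, with frequencies at most $N_i$ on the fixed torus, and decreasing sets $\mathcal W_i$. Each $\mathcal W_i$ is a finite union of closed intervals of length at least $\rho_i$. From each of these intervals, $u_i$ extends holomorphically to its complex $3\rho_i$-neighbourhood, where it satisfies
\begin{equation}
\|F(u_i,W)\|_4\le N_i^{-2\alpha},\qquad\|u_i\|_S\le N_i^{S/2},\qquad\|u_i\|_{s_1}+\|\partial_Wu_i\|_{s_1}\le\sum_{j<i}N_j^{-1}.\label{ind}
\end{equation}
We start from $u_0=0$ and $\mathcal W_0=[W_0,2W_0]$.

At step $i$ write $N=N_i$. Cut $\mathcal W_i$ into cells of length between $\rho_i/2$ and $\rho_i$, and discard those containing no width that is good for $N$. By (B) this removes measure at most $CW_0/N$. In each remaining cell pick a good width $W_*$. Let $F'_*$ and $\mathcal R_*$ be the operators at $(u_i(W_*),W_*)$. On the disc $|W-W_*|<3\rho_i$ define the holomorphic functions
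\[
f=F(u_i(W),W),\qquad \delta u=-P_N\mathcal R_*f,\qquad u_{i+1}=u_i+\delta u ,
\]
where $P_N$ now truncates in $(x,\theta)$. From \eqref{tame}, \eqref{C} and $\|u_i\|_{S+2p}\le CN^{2p+S/2}$ we get
\[
\|\delta u\|_{s_1}\lesssim N^{\beta-2\alpha},\qquad\|\delta u\|_S\lesssim N^{3p+3S/5}.
\]
The new residual is
\[
F(u_{i+1},W)=(f-F'_*\mathcal R_*f)+F'_*(1-P_N)\mathcal R_*f+(F'-F'_*)\delta u+\text{quadratic remainder}.
\]
On the disc, $F'-F_*'$ has norm $\lesssim\rho_i$. Consequently
\[
\|F(u_{i+1},W)\|_4\lesssim N^{\beta-2S/5}+N^{\beta-3\alpha}+N^{2\beta-4\alpha}.
\]
Each exponent is at most $-\frac52\alpha-1$, and $3p+\frac35S\le\frac58S-1$. So the first two bounds of \eqref{ind} hold at step $i+1$. Cauchy's estimate gives $\|\partial_W\delta u\|_{s_1}\lesssim N^{\beta-\alpha}$ for $|W-W_*|\le2\rho_i$, which proves the third.

Remove a piece of length $\rho_i/N$ from both ends of each remaining cell, and call the union of what is left $\mathcal W_{i+1}$. This costs measure at most $4W_0/N$. Extend $\delta u$ from $\mathcal W_{i+1}$ to $[W_0,2W_0]$, linearly across the gaps and by constants at the ends. Its Lipschitz constant in $H^{s_1}$ is $\lesssim N^{\beta+1-\alpha}$, so its norm and Lipschitz constant sum to at most $1/N$. Since $\sum_jN_j^{-1}\le\e^{J_1}$, the family $u_{i+1}$ is admissible. This closes the induction.

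The set $\mathcal W=\bigcap_i\mathcal W_i$ is closed and misses measure at most $CW_0/N_0\le\e^mW_0$. For $W\in\mathcal W$ the $u_i$ converge in $H^{s_1}$ to a real function $u$ with $F(u,W)=0$ and $\|u\|_{s_1}\le\e^{J_1}$. Then $\eta=\bar\eta+u$ and its potential solve \eqref{euler}, and they are of class $C^m$ by the choice of $s_1$. The bounds \eqref{main1} and \eqref{main2}, and the agreement with \eqref{series}, follow from the construction of $\bar\eta$. This proves the theorem.

In summary, the black soliton wall is the leading part of an exact gravity wave of permanent form. By symmetry, all odd harmonics of this wave vanish on the centre line and change sign across it, so the phase jump is exactly $\pi$. Away from the wall the surface is a Stokes wave up to $O(\e^m)$, despite the resonances of all its higher harmonics. Reflection in the sides of the tank also gives exact solutions on the whole plane, consisting of parallel walls a distance $2W$ apart.

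Several questions remain open. The oblique walls of \cite{TGCH} lack the reflection symmetry that closes the streamlines, and are not covered. We have not constructed a single wall on an unbounded surface, nor shown that the excluded widths really fail. The threshold $\e_0$ is not explicit, so the theorem makes no claim about a particular experiment. It also does not address stability.

\end{document}
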